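\documentclass[11pt]{amsart}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{fullpage}
\usepackage{hyperref}
\hypersetup{colorlinks,linkcolor={red},citecolor={blue},urlcolor={blue}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\rank}{\mathop{\mathrm {rk}}\nolimits}
\newcommand{\supp}{\mathop{\mathrm {supp}}\nolimits}
\newcommand{\latt}[1]{{\langle{#1}\rangle}}

\begin{document}

\title[There are no long eutactic stars of low weight without repeated vectors]{There are no long eutactic stars of low weight\\ without repeated vectors}
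\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Root systems yield holomorphic theta blocks with $N$ distinct factors and weight about $\sqrt{N}$. Gritsenko, Skoruppa and Zagier showed that a holomorphic theta block with $N$ factors has weight $\gg\log N$, and that the weight can be $\ll(\log N)^3$. We prove that such low weights require repeated factors: in any rank, a eutactic star with distinct vectors has weight at least a fixed power of $N$. More generally, a holomorphic theta block of weight $k$ in which no factor occurs more than $r$ times has at most $(7k)^{O(r^8)}$ factors, and the exponent must grow like a power of $r$. The same method gives the lower bound $\exp\big(N^{1/(\log\log N)^{17}}\big)$ for the maximum of an Erd\H{o}s--Szekeres product with $N$ distinct exponents of at most quasi-polynomial size.
\end{abstract}

\maketitle

\section{Introduction and the statement of the main results}
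Consider a positive definite integral lattice $L$, with bilinear form $(-,-)$ and dual $L'$. A \textit{eutactic star} of \textit{length} $N$ on $L$ is a family $\mathbf{s}=(s_1,\dots,s_N)$ of nonzero vectors of $L'$ for which $\sum_j (s_j,x)^2=(x,x)$ identically on $L$. For $k\in\frac12\ZZ$, Gritsenko, Skoruppa and Zagier \cite{GSZ} attach to it the \textit{theta block} of weight $k$
\begin{equation}\label{eq:block}
\eta(\tau)^{2k-N}\prod_{j=1}^N\vartheta\big(\tau,(s_j,\mathfrak{z})\big),
\end{equation}
where $\eta$ is the Dedekind eta function and $\vartheta$ is the odd Jacobi theta function. This function transforms like a Jacobi form of index $L$. Its behaviour at infinity is governed by the periodic Bernoulli function
$$
B_2(x)=\{x\}^2-\{x\}+\frac16=\frac{1}{\pi^2}\sum_{n=1}^\infty\frac{\cos 2\pi nx}{n^2}.
$$

\begin{definition}
The \textit{weight} of $\mathbf{s}$ is the real number
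$$
k(\mathbf{s})=-6\min_{x\in L\otimes\RR}\ \sum_{j=1}^N B_2\big((s_j,x)\big).
$$
The \textit{multiplicity} of $\mathbf{s}$ is the largest number of indices $j$ for which the vectors $s_j$ agree up to sign.
\end{definition}

The block \eqref{eq:block} is a holomorphic Jacobi form precisely when $k\geq k(\mathbf{s})$; see \cite[Proposition 5.2]{GSZ} for rank one and \cite[Section 1]{Wan} for the form of this criterion in several variables. Any finite family of nonzero integral linear forms becomes a eutactic star once we divide by their common kernel and take the sum of their squares as the quadratic form. Thus the condition on $\mathbf{s}$ only fixes the index.

One always has $k(\mathbf{s})\geq\frac12\rank(L)$. By the Macdonald identities \cite{Mac}, equality holds for the positive roots of a root system. Answering a question of Skoruppa, Wang \cite{Wan} proved that there is no other case of equality, and Sun, Wang and Williams \cite{SWW} extended this to theta quotients. In particular, a star of the smallest possible weight has multiplicity one, and its length is $O(k(\mathbf{s})^2)$.

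Behind Skoruppa's question lies a central problem of \cite{GSZ}: how long can a holomorphic theta block of given weight be? It is shown there that the least weight in length $N$ lies between constant multiples of
\begin{equation}\label{eq:GSZ}
\log N \quad\text{and}\quad (\log N)^3.
\end{equation}
The upper bound is of the same order as that of Belov and Konyagin \cite{BK} for nonnegative cosine polynomials with integer coefficients. So there are stars vastly longer than the root systems of the same weight. Our main result says that this happens only when vectors are repeated many times.

\begin{theorem}\label{MTH}
There is an effective absolute constant $c$ such that every eutactic star $\mathbf{s}$ of length $N$ and multiplicity at most $r$, on a lattice of any rank, satisfies
$$
N\leq \big(7k(\mathbf{s})\big)^{c\,r^8}.
$$
\end{theorem}

For bounded multiplicity, this replaces the logarithm in \eqref{eq:GSZ} by a power of $N$. The shape of the bound cannot be improved in either variable.

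\begin{corollary}\label{cor}
\noindent
\begin{enumerate}
\item The least weight of a eutactic star of length $N$ and multiplicity one lies between $\frac17N^{1/c}$ and $4N^{1/2}$.
\item Let $E(r)$ be the least exponent such that $N\leq(7k(\mathbf{s}))^{E(r)}$ for all stars of multiplicity at most $r$. Then $r^{1/3}/\log r\ll E(r)\ll r^8$ as $r\to\infty$.
\end{enumerate}
\end{corollary}

Our constant $c$ is very large. We do not determine the best exponents, and we do not close the gap in \eqref{eq:GSZ} for unrestricted multiplicities.

Theorem \ref{MTH} is related to Chowla's cosine problem. If $a_1,\dots,a_N$ are distinct positive integers and $\sum_j\cos 2\pi a_jx\geq-\kappa$ for all $x$, then the Fourier series of $B_2$ shows that the corresponding star of rank one has weight at most $\kappa$. Hence the theorem contains the statement that $\kappa$ is at least a power of $N$. That statement was proved in 2025, with far better exponents, by Bedert \cite{Bed} and by Jin, Milojevi\'c, Tomon and Zhang \cite{JMTZ}; see also \cite{Sha}. Those proofs use exact identities satisfied by the finitely many values of the Fourier coefficients. The nonnegative function attached to a theta block has infinitely many distinct coefficients, and the M\"obius inversion which recovers the cosine sum from it destroys positivity. What survives is a pointwise majorant with bounded Fourier coefficients. We prove in Theorem \ref{th:dominated} that this alone forces a polynomial bound.

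The same criterion applies to the leading $q$-coefficient of a theta block in one variable. Erd\H{o}s and Szekeres \cite{ES} asked how small
$$
M(a_1,\dots,a_N)=\max_{|\zeta|=1}\ \prod_{j=1}^N\big|1-\zeta^{a_j}\big|
$$
can be. With repeated exponents, $\log M$ can be $O((\log N)^4)$ by \cite{BK}. For distinct exponents, Bourgain and Chang \cite{BC} constructed examples with $a_j=O(N)$ and $\log M\leq N^{1/2+o(1)}$. They also proved that $M$ is exponentially large when the exponents fill almost all of an initial interval. We obtain a nearly polynomial lower bound for $\log M$ that holds even for extremely sparse sets of exponents.

\begin{theorem}\label{MTH2}
There is an absolute constant $c'>0$ such that for all $N\geq2$ and all positive integers $a_1<\dots<a_N$,
$$
\log M(a_1,\dots,a_N)\geq \frac{c'}{\log N}\,N^{c'/\ell^{16}},\qquad\text{where }\ell=\log\log(a_N+15).
$$
In particular, if $a_N\leq\exp\big((\log N)^{\alpha}\big)$ and $N$ is large in terms of $\alpha$, then $\log M\geq N^{1/(\log\log N)^{17}}$.
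\end{theorem}

The proof combines three known devices. Testing a majorant against a convolution square (Lemma \ref{lem:average}) is an idea of Bedert \cite{Bed}. Lemma \ref{lem:shift} is the dependent random choice from Gowers' proof of the Balog--Szemer\'edi theorem \cite{Gow}. The bounded polynomials of Lemma \ref{lem:test} are of the kind used for Littlewood's $L^1$ problem by Cohen \cite{Coh} and Fournier \cite{Fou}, and we estimate their error terms in $\ell^2$ as McGehee, Pigno and Smith do \cite{MPS}. The new step is to build the test polynomial from a bounded number of random frequencies. Such a configuration has many translates inside the support, and averaging over them removes the constant term of the majorant, which is its only large coefficient.

\section{A proof of Theorem \ref{MTH}}
Let $\TT=\RR/\ZZ$ and $e(x)=e^{2\pi ix}$. For a finitely supported function $f:\ZZ\to\RR$ we write
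$$
\widehat f(x)=\sum_{n\in\ZZ}f(n)e(nx),\qquad \|f\|_A=\int_\TT|\widehat f|,\qquad \|f\|_2^2=\sum_{n\in\ZZ}f(n)^2.
$$
The norm $\|\cdot\|_A$ is translation invariant and satisfies $|f(n)|\leq\|f\|_A$ and $\|fg\|_A\leq\|f\|_A\|g\|_A$. For a trigonometric polynomial $P(x)=\sum_m p_me(mx)$ we put
$$
\latt{f,P}=\sum_m p_mf(m)=\int_\TT\widehat f(x)P(-x)\,dx.
$$
The constants $c_0,c_1,\dots$ and all implied constants are absolute and effective.

\begin{definition}
Let $C\geq1$ and $K\geq2$. We say that $f$ is \textit{$(C,K)$-dominated} if there is $W\in L^1(\TT)$ with $|\widehat f|\leq W$ almost everywhere, whose Fourier coefficients $w(m)=\int_\TT W(x)e(-mx)\,dx$ satisfy
$$
w(0)\leq K\qquad\text{and}\qquad |w(m)|\leq C\quad\text{for all $m\neq0$}.
$$
\end{definition}

If $f$ is $(C,K)$-dominated, then $\|f\|_A\leq K$. Moreover, for every $d\in\ZZ$,
\begin{equation}\label{eq:product}
n\mapsto f(n)f(n+d)\quad\text{is $(C^2,K^2)$-dominated}.
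\end{equation}
Indeed, its Fourier transform is bounded by $W*W$, which has the coefficients $w(m)^2$.

We first bound the support of a dominated function with integer values.

\begin{theorem}\label{th:dominated}
If $f:\ZZ\to\ZZ_{\geq0}$ is finitely supported and $(C,K)$-dominated, then $|\supp f|\leq K^{c_0C^8}$.
\end{theorem}

The proof needs four lemmas. The first says that the role of $K$ is taken over by $C$ after averaging against a weight which is widely spread and has small norm $\|\cdot\|_A$.

\begin{lemma}\label{lem:average}
Let $g$ be $(C,K)$-dominated, let $b:\ZZ\to\RR$ be finitely supported, and let $P$ be a trigonometric polynomial with $|P|\leq1$ on $\TT$. Then
$$
\Big|\sum_{n\in\ZZ}b(n)^2\latt{g(n+\cdot),P}\Big|\leq C\|b\|_2^2+K\|b\|_A^2.
$$
\end{lemma}

\begin{proof}
The sum equals $\int_\TT\widehat g(x)P(-x)\widehat{b^2}(-x)\,dx$. Let $h=|\widehat b|$, with Fourier coefficients $h_m$. Since $b$ is real and $\widehat{b^2}=\widehat b*\widehat b$, we have $|\widehat{b^2}(-x)|\leq (h*h)(x)$. The sum is therefore at most
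$$
\int_\TT W\cdot(h*h)=\sum_{m\in\ZZ}w(-m)h_m^2\leq Kh_0^2+C\sum_{m\neq0}|h_m|^2
$$
in absolute value. Now $h_0=\|b\|_A$, and $\sum_m|h_m|^2=\|b\|_2^2$ by Parseval's identity.
\end{proof}

The second lemma selects a large part of the support in which almost all differences lie in one small set.

\begin{lemma}\label{lem:shift}
Let $f:\ZZ\to\ZZ_{\geq0}$ have a support $S$ of size $N\geq1$, let $\|f\|_A\leq K$, and let $0<\delta\leq1$. Write $S_d=S\cap(S-d)$. There exist $d\in\ZZ$ and $D\subset\ZZ$ such that $|D|\leq N/\delta$,
$$
|S_d|\geq \frac{N}{3K^6}\qquad\text{and}\qquad \#\{(u,v)\in S_d^2: u-v\notin D\}\leq3K^6\delta\,|S_d|^2.
$$
\end{lemma}

\begin{proof}
Let $D=\{m:|S_m|\geq\delta N\}$. Since $\sum_m|S_m|=N^2$, we have $|D|\leq N/\delta$. Let $\beta(d)$ be the number of pairs $(u,v)\in S_d^2$ with $u-v\notin D$. A pair $(u,v)\in S^2$ lies in $S_d^2$ for exactly $|S_{u-v}|$ values of $d$. Hence $\sum_d\beta(d)\leq\delta N^3$.

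On the other hand, $1\leq f\leq K$ on $S$, so H\"older's inequality gives
$$
K^4\sum_d|S_d|^2\geq\sum_d\Big(\sum_nf(n)f(n+d)\Big)^2=\int_\TT|\widehat f|^4\geq\frac{\|f\|_2^6}{\|f\|_A^2}\geq\frac{N^3}{K^2}.
$$
It follows that
$$
\sum_d\Big(|S_d|^2-\frac{N|S_d|}{3K^6}-\frac{\beta(d)}{3K^6\delta}\Big)\geq\frac{N^3}{3K^6}>0.
$$
Any $d$ whose summand is positive has the required properties.
\end{proof}

The third lemma controls the cost of restricting to an interval.

\begin{lemma}\label{lem:cut}
Let $g:\ZZ\to\ZZ$ be finitely supported with $\|g\|_A\leq K$, where $K\geq2$. Then $\|g\mathbf{1}_I\|_A\leq K^{c_1}$ for every interval $I\subset\ZZ$, finite or not.
\end{lemma}

\begin{proof}
We use two classical theorems. By McGehee, Pigno and Smith \cite{MPS}, a trigonometric polynomial with $n$ nonzero coefficients, all of modulus at least one, has $L^1$ norm $\gg\log n$. By M.~Riesz \cite[Chapter VII]{Zyg}, restricting Fourier coefficients to an interval is an operator of norm $O(1/(p-1))$ on $L^p(\TT)$ for $1<p\leq2$, uniformly in the interval.

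The first theorem gives $\max|\widehat g|\leq K|\supp g|\leq \exp(\lambda)$ for some $\lambda$ with $1\leq\lambda\ll K$. For $p=1+1/\lambda$ we deduce
$$
\|\widehat g\|_{L^p}\leq K^{1/p}\exp\big(\lambda(1-1/p)\big)\leq 3K.
$$
The second theorem then gives $\|g\mathbf{1}_I\|_A\ll\lambda K\ll K^2$.
\end{proof}

The last lemma provides the test polynomials.

\begin{lemma}\label{lem:test}
Let $J\geq1$, $\varepsilon=1/(2\sqrt J)$ and $\rho=(1+1/J)^{-1/2}$. For $\mathbf{n}=(n_1,\dots,n_J)\in\ZZ^J$ define polynomials $P_j=P_j^{\mathbf{n}}$ with real coefficients by $P_0=0$ and
\begin{equation}\label{eq:recursion}
P_j(x)=\rho\Big(P_{j-1}(x)+\varepsilon\, e(n_jx)-\varepsilon\, P_{j-1}(x)^2e(-n_jx)\Big),\qquad 1\leq j\leq J.
\end{equation}
\begin{enumerate}
\item We have $|P_j|\leq1$ on $\TT$.
\item Adding an integer $n$ to every entry of $\mathbf{n}$ multiplies $P_j(x)$ by $e(nx)$.
\item If $n_1<\dots<n_J$, then all frequencies of $P_j$ are at most $n_j$. For $j\geq2$, all frequencies of $P_{j-1}(x)^2e(-n_jx)$ are less than $n_{j-1}$.
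\end{enumerate}
\end{lemma}

\begin{proof}
Fix $z$ with $|z|=1$. For $|u|=1$ we have $u+\varepsilon z-\varepsilon u^2\bar z=u\big(1+\varepsilon(z\bar u-u\bar z)\big)$. As $z\bar u-u\bar z$ is purely imaginary, this has modulus at most $(1+4\varepsilon^2)^{1/2}=\rho^{-1}$. By the maximum principle the same bound holds for $|u|\leq1$, and (1) follows by induction. Parts (2) and (3) also follow by induction, the latter because $2n_{j-1}-n_j<n_{j-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:dominated}]
Let $N=|\supp f|\geq1$ and
$$
J=\big\lceil49(C^2+3)^2\big\rceil,\qquad\text{so that}\quad 784\leq J\leq785\,C^4.
$$
It is enough to prove $N\leq K^{O(J^2)}$. We apply Lemma \ref{lem:shift} with $\delta=K^{-20J}$ and set
$$
g(n)=f(n)f(n+d),\qquad \sigma=\|g\|_2^2.
$$
By \eqref{eq:product}, $g$ is $(C^2,K^2)$-dominated. Its support is $S_d$, on which $1\leq g\leq K^2$. Hence
\begin{equation}\label{eq:sigma}
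\sigma\geq|S_d|\geq K^{-8}N.
\end{equation}

We cut $g$ into $J$ consecutive pieces of rapidly increasing size. Put $\sigma_j=K^{8(j-J)}\sigma$ for $1\leq j\leq J$. If $\sigma_1<K^4$, then $N\leq K^{8J+4}$ by \eqref{eq:sigma} and we are done. So assume $\sigma_1\geq K^4$. Let $y_0=-\infty$, and let $y_j$ be the least integer with $\sum_{n\leq y_j}g(n)^2\geq\sigma_j$. Each term is at most $K^4$, so
\begin{equation}\label{eq:initial}
\sigma_j\leq\sum_{n\leq y_j}g(n)^2\leq2\sigma_j.
\end{equation}
Let $b_j$ be the restriction of $g$ to $(y_{j-1},y_j]$. By \eqref{eq:initial} and Lemma \ref{lem:cut},
\begin{equation}\label{eq:pieces}
\|b_j\|_2^2\geq\tfrac12\sigma_j\geq K^{-8J}\sigma\qquad\text{and}\qquad\|b_j\|_A\leq K^{2c_1}.
\end{equation}
Choose $n_1,\dots,n_J$ independently at random, with $n_j$ distributed according to
$$
\nu_j(n)=b_j(n)^2/\|b_j\|_2^2.
$$
Then $n_1<\dots<n_J$, and $\max\nu_j\leq K^4/\|b_j\|_2^2$. We estimate the expectation of
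$$
X=\latt{g,P_J^{\mathbf{n}}}
$$
in two ways.

\smallskip
\textit{The lower bound.} Let $2\leq j\leq J$ and fix $n_1,\dots,n_{j-1}$. The average of $P_{j-1}(x)^2e(-n_jx)$ over $n_j$ is the polynomial
$$
Q(x)=P_{j-1}(x)^2\,\widehat{\nu_j}(-x).
$$
By Lemma \ref{lem:test}, all frequencies of $Q$ are less than $y_{j-1}$, and
$$
\int_\TT|Q|^2\leq\|\nu_j\|_2^2\leq\max\nu_j\leq\frac{2K^4}{\sigma_j}.
$$
The Cauchy--Schwarz inequality and \eqref{eq:initial} yield
$$
|\latt{g,Q}|^2\leq2\sigma_{j-1}\cdot\frac{2K^4}{\sigma_j}=\frac{4}{K^4}\leq\frac14.
$$
We always have $g(n_j)\geq1$. Therefore \eqref{eq:recursion} gives
$$
\EE\latt{g,P_j}\geq\rho\Big(\EE\latt{g,P_{j-1}}+\frac\varepsilon2\Big).
$$
This also holds for $j=1$, because $P_0=0$. By iteration and $\rho^J\geq \exp(-1/2)$, we obtain
\begin{equation}\label{eq:lower}
\EE X\geq\frac{\varepsilon}{2}J\rho^J\geq\frac{\sqrt J}{7}\geq C^2+3.
\end{equation}

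\smallskip
\textit{The upper bound.} Let $\mathcal{G}$ be the event that $n_j-n_J\in D$ for all $j<J$. By Lemma \ref{lem:shift}, \eqref{eq:sigma} and \eqref{eq:pieces}, the probability that $n_j-n_J\notin D$ is at most
$$
3K^6\delta\,|S_d|^2\cdot\max\nu_j\cdot\max\nu_J\leq3K^6\delta\sigma^2\Big(\frac{K^{8J+4}}{\sigma}\Big)^2=3K^{14-4J}.
$$
Since $|X|\leq\|g\|_A\leq K^2$, the complement of $\mathcal{G}$ contributes at most $3JK^{16-4J}\leq1$ to $\EE X$.

On $\mathcal{G}$ we group together the tuples which differ by a translation. Write $n_j=n+t_j$, where $\mathbf{t}=(t_1,\dots,t_J)$ has $t_J=0$, and put
$$
b_{\mathbf{t}}(n)=\prod_{j=1}^Jb_j(n+t_j),\qquad Z=\prod_{j=1}^J\|b_j\|_2^2.
$$
The tuple $\mathbf{n}$ has probability $b_{\mathbf{t}}(n)^2/Z$. In particular, the sum of $\|b_{\mathbf{t}}\|_2^2$ over all such $\mathbf{t}$ is $Z$. From \eqref{eq:sigma} and \eqref{eq:pieces} we get
$$
\|b_{\mathbf{t}}\|_A\leq K^{2c_1J}\qquad\text{and}\qquad Z\geq K^{-8J^2-8J}N^J.
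$$
By Lemma \ref{lem:test}\,(2), $X=\latt{g(n+\cdot),P_J^{\mathbf{t}}}$. We apply Lemma \ref{lem:average} to each $\mathbf{t}$ separately and find
\begin{align*}
\EE(X\mathbf{1}_{\mathcal{G}})
&=\frac1Z\sum_{\mathbf{t}\in D^{J-1}\times\{0\}}\ \sum_{n\in\ZZ}b_{\mathbf{t}}(n)^2\latt{g(n+\cdot),P_J^{\mathbf{t}}}\\
&\leq\frac1Z\sum_{\mathbf{t}\in D^{J-1}\times\{0\}}\Big(C^2\|b_{\mathbf{t}}\|_2^2+K^2\|b_{\mathbf{t}}\|_A^2\Big)\\
&\leq C^2+\frac{(K^{20J}N)^{J-1}K^{2+4c_1J}}{K^{-8J^2-8J}N^J}
\leq C^2+\frac{K^{c_2J^2}}{N}.
\end{align*}
Thus $\EE X\leq C^2+1+K^{c_2J^2}/N$. Comparison with \eqref{eq:lower} gives $N\leq K^{c_2J^2}$, as required.
\end{proof}

\begin{remark}\label{rem:signed}
If $f$ is $(C,K)$-dominated and takes integer values of both signs, then Theorem \ref{th:dominated} applies to $f^2$ by \eqref{eq:product}. Hence $|\supp f|\leq K^{2c_0C^{16}}$.
\end{remark}

We can now pass to eutactic stars.

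\begin{proof}[Proof of Theorem \ref{MTH}]
Let $k=k(\mathbf{s})$. Choose $v\in L$ which is orthogonal neither to any $s_j$ nor to any nonzero vector $s_i\pm s_j$. The numbers $a_j=|(s_j,v)|$ are positive integers, and no value occurs more than $r$ times among them. Define
$$
f(m)=\#\{j:a_j=|m|\},\qquad\text{so that}\quad\widehat f(x)=2\sum_{j=1}^N\cos2\pi a_jx.
$$
Restricting the definition of $k$ to the line $\RR v$, we see that
\begin{equation}\label{eq:G}
G(x):=\frac{\pi^2k}{3}+\sum_{n=1}^\infty\frac{\widehat f(nx)}{n^2}=2\pi^2\Big(\frac k6+\sum_{j=1}^NB_2(a_jx)\Big)\geq0.
\end{equation}
For $m\neq0$, the $m$-th Fourier coefficient of $G$ is $\sum_{n\mid m}f(m/n)/n^2$, which lies between $f(m)$ and $\pi^2r/6$. No coefficient of a nonnegative function exceeds its mean. Hence
\begin{equation}\label{eq:mult}
1\leq\max f\leq\pi^2k/3,
\end{equation}
and in particular $7k\geq2$.

M\"obius inversion of \eqref{eq:G} gives $\sum_{n\geq1}\mu(n)n^{-2}G(nx)=2k+\widehat f(x)$. Therefore
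$$
|\widehat f(x)|\leq W(x):=2k+\sum_{n=1}^\infty\frac{|\mu(n)|}{n^2}\,G(nx).
$$
As $\sum_n|\mu(n)|/n^2=15/\pi^2$, the mean of $W$ is $7k$, and its other Fourier coefficients are at most $5r/2$ in absolute value. So $f$ is $(5r/2,7k)$-dominated, and Theorem \ref{th:dominated} yields
$$
N\leq r\,|\supp f|\leq r\,(7k)^{c_0(5r/2)^8}\leq(7k)^{c\,r^8}.\qedhere
$$
\end{proof}

\begin{remark}
Suppose that a theta quotient $\eta^{2k}\prod_{a\geq1}(\vartheta(\tau,az)/\eta)^{f(a)}$ with $|f(a)|\leq r$ and $f\neq0$ is a holomorphic Jacobi form. Extend $f$ to an even function with $f(0)=0$. Then \eqref{eq:G} is replaced by the same inequality $G\geq0$ for this $f$, since $G/4\pi^2$ is the order of the quotient at infinity \cite{GSZ}. The coefficient of $G$ at the least $a$ with $f(a)\neq0$ again shows that $7k\geq2$. By the proof above and Remark \ref{rem:signed}, at most $(7k)^{O(r^{16})}$ of the exponents $f(a)$ are nonzero.
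\end{remark}

\begin{proof}[Proof of Corollary \ref{cor}]
The lower bound in (1) and the upper bound in (2) restate Theorem \ref{MTH}.

For the upper bound in (1), let $n$ be least with $n(n+1)/2\geq N$, so that $n<1+\sqrt{2N}$. The star of the root system $A_n$ has length $n(n+1)/2$, multiplicity one and weight $n/2$. We delete fewer than $n$ of its vectors to reach length $N$. Since $B_2\leq1/6$, each deletion raises the weight by at most one. The resulting weight is at most $3n/2\leq4\sqrt N$.

For the lower bound in (2), let $r$ be large and $N=\lfloor\exp(c_3r^{1/3})\rfloor$. If $c_3>0$ is small enough, then \eqref{eq:GSZ} provides a star of rank one and length $N$ whose weight is at most $r/4$. By \eqref{eq:mult} its multiplicity is at most $r$. Therefore $E(r)\geq\log N/\log(2r)\gg r^{1/3}/\log r$.
\end{proof}

\section{A proof of Theorem \ref{MTH2}}
For Erd\H{o}s--Szekeres products the weights $1/n^2$ in \eqref{eq:G} become $1/n$. The M\"obius inversion must then be truncated, and the coefficients of the majorant grow slowly with the size of the exponents.

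\begin{proof}[Proof of Theorem \ref{MTH2}]
Write $M=M(a_1,\dots,a_N)$. The product is a polynomial with at least two nonzero integer coefficients, so $M\geq\sqrt2$. Let $f$ be the indicator function of $\{\pm a_1,\dots,\pm a_N\}$. In $L^2(\TT)$ we have
$$
U(x):=2\log M-2\sum_{j=1}^N\log|1-e(a_jx)|=2\log M+\sum_{n=1}^\infty\frac{\widehat f(nx)}{n},
$$
and $U\geq0$ by the definition of $M$. Put $Y=N^3$. Then
$$
\sum_{n\leq Y}\frac{\mu(n)}{n}\,U(nx)=\lambda+\widehat f(x)+R(x),
$$
where
$$
\lambda=2\log M\sum_{n\leq Y}\frac{\mu(n)}{n},\qquad R(x)=\sum_{q>Y}\frac{\gamma(q)}{q}\,\widehat f(qx),\qquad\gamma(q)=\sum_{n\mid q,\ n\leq Y}\mu(n).
$$
The divisor bound gives $\gamma(q)\ll q^{1/6}$. Applying Parseval's identity to the contribution of each $a_j$ separately, we obtain
$$
\|R\|_{L^2}\ll N\Big(\sum_{q>Y}q^{-5/3}\Big)^{1/2}\ll NY^{-1/3}=1.
$$

Now $|\widehat f|\leq W$ for
$$
W(x)=|\lambda|+|R(x)|+\sum_{n\leq Y}\frac{|\mu(n)|}{n}\,U(nx).
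$$
Its mean satisfies $w(0)\ll\log M\log N$. Let $\omega(q)$ denote the number of distinct prime factors of $q$. For $m\neq0$ we have
$$
|w(m)|\leq\|R\|_{L^2}+\sum_{q\mid m}\frac{2^{\omega(q)}}{q}\,f(m/q).
$$
If $|m|>a_N^3$, then the last sum has at most $N$ nonzero terms. Each has $q>a_N^2\geq N^2$ and is $\ll q^{-1/2}$, so the sum is $O(1)$. If $|m|\leq a_N^3$, then the sum is at most
$$
\prod_{p\mid m}\frac{p+1}{p-1}\leq\prod_{p\mid m}\Big(1-\frac1p\Big)^{-2}\ll\big(\log\log(|m|+15)\big)^2\ll\ell^2,
$$
by the standard lower bound for Euler's totient function.

Thus $f$ is $(c_4\ell^2,\,c_4\log M\log N)$-dominated for a sufficiently large $c_4$. Theorem \ref{th:dominated} gives
$$
2N\leq\big(c_4\log M\log N\big)^{c_0c_4^8\ell^{16}},
$$
which is the first assertion. If $a_N\leq\exp((\log N)^\alpha)$, then $\ell\leq(\alpha+1)\log\log N$ for large $N$, and the second assertion follows.
\end{proof}

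\end{document}
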